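\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\par\medskip\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}
\newcommand{\htwo}{H^{2|2}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ig}{\operatorname{IG}}
\newcommand{\sk}[1]{\left\langle{#1}\right\rangle}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}

\begin{document}

\begin{center}
{\LARGE Recurrence and transience of reinforced\\[2mm] processes on arbitrary graphs}\\[4mm]
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
We determine the graphs on which the vertex-reinforced jump process and linearly edge-reinforced random walk have a transient phase. On a graph of bounded degree, such a phase exists if and only if there are bounded conductances for which the escape probabilities of ordinary random walk are bounded away from zero. On every locally finite graph, the critical weights of both processes are given, up to universal additive and multiplicative constants, by a variational formula involving effective resistances. No symmetry, growth, or isoperimetric assumption is made. The proof bounds the non-linear hyperbolic supersymmetric sigma model on an arbitrary finite graph from both sides by the spherical model. The upper bound also gives a local criterion for positive recurrence.\footnote{MSC2020 subject classifications: Primary 60K35, 60K37; secondary 82B20, 31C20.}
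\end{abstract}

\section{Models and Results}

\subsection{Motivation}

On every graph of bounded degree, the vertex-reinforced jump process (vrjp) and linearly edge-reinforced random walk (errw) are recurrent for small initial weights \cite{ST15,ACK14}. Their behavior for large weights depends on the geometry. Disertori, Merkl, and Rolles \cite{DMR24} single out the question of positive recurrence on $\Z^2$ for all weights. They suggest a renormalization flow, in which restriction to fewer and fewer vertices makes the effective weights small, and they carry this out for subdivided graphs. Behind their question lies a general one: which geometries force a reinforced process to be recurrent, however large its initial weights are?

We answer this for all locally finite graphs. The criterion is deterministic and is the same for both processes. We use the restriction formula underlying \cite{DMR24}, but only for restrictions to one or two vertices besides the pinning point. A maximum principle takes the place of the iteration over scales, which is why no regularity of the graph is needed.

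\subsection{Reinforced processes}

Let $G=(\Lambda,E)$ be an infinite, connected, locally finite graph without self-loops. Vrjp with weights $W_e>0$, $e\in E$, jumps from $i$ to a neighbor $j$ at rate $W_{ij}(1+\ell_j)$, where $\ell_j$ is the time it has spent at $j$ so far. Errw with initial weight $a>0$ chooses among the edges at its current position with probabilities proportional to $a$ plus the number of their previous crossings. We call either process \emph{recurrent} if it almost surely visits every vertex infinitely often. With $\sup\emptyset=0$, set
\begin{align}
W_c&:=\sup\{W>0:\text{vrjp with constant weights $W$ is recurrent}\},\\
a_c&:=\sup\{a>0:\text{errw with initial weight $a$ is recurrent}\}.
\end{align}
By Poudevigne's monotonicity theorem \cite{Pou24}, the processes are recurrent for all weights below these values. We say that a process has a \emph{transient phase} if its critical weight is finite.

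For an edge $e=\{i,j\}$, endowed with an arbitrary direction, we write $\nabla_ef=f_i-f_j$. In sums over $e$, the letters $i,j$ denote the endpoints of $e$.

\begin{definition}[Resistance threshold]
For $\varphi:\Lambda\to(0,\infty)$, let $R_\varphi(x)\in(0,\infty]$ be the effective resistance from $x$ to infinity for the conductances $\varphi_i\varphi_j$, that is,
\begin{align}
\frac1{R_\varphi(x)}=\inf\Big\{\sum_{e\in E}\varphi_i\varphi_j(\nabla_ef)^2:\ f\text{ has finite support},\ f_x=1\Big\}.
\end{align}
We write $R(x)$ in the case $\varphi\equiv1$. The resistance threshold of $G$ is
\begin{align}\label{eq:kappa}
\kappa(G):=\inf_{\varphi\text{ bounded}}\ \sup_{x\in\Lambda}\ \varphi_x^2R_\varphi(x)\in[0,\infty].
\end{align}
\end{definition}

Multiplying $\varphi$ by a constant does not change $\varphi_x^2R_\varphi(x)$. The following is our main result.

\begin{theorem}[Critical weights]\label{thm:main}
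There is a universal constant $c_1\ge1$ such that for every graph $G$ as above,
\begin{align}\label{eq:main}
\frac{\kappa(G)}{c_1}\le\max\{W_c,1\},\qquad W_c\le3\kappa(G),\qquad W_c\le a_c\le W_c+1.
\end{align}
In particular, each of the two processes has a transient phase if and only if $\kappa(G)<\infty$.
\end{theorem}

We have not optimized the constants, and the theorem says nothing about the behavior at the critical weights. The maximum with $1$ cannot be dropped: on regular trees of large degree, the criterion in \cite{BS12} shows that $W_c$ is of smaller order than $\kappa(G)$.

\begin{corollary}[Graphs with a transient phase]\label{cor:geometry}
\mbox{}
\begin{enumerate}
\item One has $\liminf_{x\to\infty}R(x)\le\kappa(G)\le\sup_xR(x)$. Hence, if $R(x)\to\infty$ as $x\to\infty$, both processes are recurrent for all constant weights.
\item Let $G$ have bounded degree. The processes have a transient phase if and only if there are bounded positive conductances on $E$ whose reversible Markov chain satisfies $\inf_xP_x(\text{no return to }x)>0$.
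\item Among graphs of bounded degree, the existence of a transient phase is invariant under rough isometries.
\end{enumerate}
\end{corollary}

\paragraph{Examples.}
On a vertex-transitive graph, $\kappa(G)$ is the effective resistance from a vertex to infinity. Two inhomogeneous examples show why the function $\varphi$ appears in general.

Replace every edge in generation $n$ of the binary tree by a square grid of side length $n$, attached at two opposite corners. Simple random walk on this graph is transient, and Bernoulli percolation has $p_c<1$. However, $R(x)$ is at least of order $\log n$ in generation $n$. Thus, vrjp and errw are recurrent for all weights.

Next, take $\lambda>1$ and a spherically symmetric tree with at least $\lambda^{3n}$ vertices in generation $n$ for large $n$. Choosing $\varphi=\lambda^{-n}$ in generation $n$ and sending the current through the root shows $\kappa(G)<\infty$. Such a tree may have arbitrarily long runs of generations without branching, and then $R$ is unbounded on each of its subgraphs.

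\medskip
The method also gives positive recurrence under a local condition.

\begin{theorem}[Local criterion for positive recurrence]\label{thm:posrec}
Let the degrees of $G$ be bounded by $d$, and let $W>0$. Assume that for some $n\in\N$, every vertex $y$ has effective resistance at least $2c_1\max\{W,1\}$ to the complement of the ball of radius $n$ around $y$, all conductances being $1$. Then, the discrete-time process associated to vrjp with constant weights $W$ and errw with $a=W$ are mixtures of positive recurrent reversible Markov chains.
\end{theorem}

On $\Z^2$, the hypothesis holds for every $W$. On the $2^r$-subdivision of a graph with degrees bounded by $d$, it holds if $\max\{W,1\}$ is at most a small constant times $2^r/d$. This is the order in $r$ obtained in \cite[Theorems 1.4 and 1.5]{DMR24}.

\paragraph{Comparison with previous work.}
The transience results in the literature concern particular classes of graphs. They include trees \cite{Pem88,DV04,BS12}, non-amenable graphs \cite{ACK14}, the lattices $\Z^d$ with $d\ge3$ \cite{DSZ10,ST15,DST15}, and long-range models on $\Z^d$ \cite{DMR23}. In the other direction, both processes are recurrent whenever simple random walk is recurrent \cite{Pou24}. On $\Z^2$, polynomial decay of the mixing field was shown in \cite{Sab21,KP21}. The main contribution here is the first inequality in \eqref{eq:main}, which makes the criterion necessary as well as sufficient on every graph.

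Two recent developments for other models are related in spirit. Bounded $R$ implies $p_c<1$ for percolation \cite{EST25}, and the $O(N)$ models on $\Z^2$ with $N\ge3$ have exponential decay at all temperatures \cite{OAI26,DHY26}. We do not use these results.

\subsection{Non-linear hyperbolic supersymmetric sigma model}

Now let $G=(\Lambda,E)$ be finite and connected, with a pinning point $\rho\in\Lambda$ and weights $W\in(0,\infty)^E$. Set $\Lambda_-=\Lambda\setminus\{\rho\}$. We only need the horospherical marginal of the $\htwo$ model \cite{DSZ10}. This is the probability measure on $\{u\in\R^\Lambda:u_\rho=0\}$ given by
\begin{align}\label{eq:mu}
\mu^W(du)=e^{-\sum_eW_e(\cosh\nabla_eu-1)}
\Big(\sum_T\prod_{e\in T}W_ee^{u_i+u_j}\Big)^{1/2}
\prod_{y\in\Lambda_-}\frac{e^{-u_y}\,du_y}{\sqrt{2\pi}},
\end{align}
where $T$ runs over the spanning trees of $G$. We denote its expectation by $E^W$ and write $\psi_y=e^{u_y}$.

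\begin{fact}[{\cite[Theorems 1 and 2]{ST15}}]\label{fact:mixture}
On a finite graph, the discrete-time process associated to vrjp started at $\rho$ is a mixture of the reversible Markov chains with conductances $W_{ij}\psi_i\psi_j$, with mixing measure $\mu^W$. On any locally finite graph, errw has the law of the discrete-time process associated to vrjp with independent $\operatorname{Gamma}(a,1)$ weights.
\end{fact}

\begin{definition}[Spherical model]
For $k\in(0,\infty)^E$, let $K^k$ be the positive definite $\Lambda\times\Lambda$ matrix with diagonal entries $1$ whose inverse has the entries $-k_{ij}$ for $\{i,j\}\in E$ and $0$ at all other off-diagonal positions.
\end{definition}

Existence and uniqueness are recalled in Lemma \ref{le:spherical}. The matrix $K^k$ is the two-point function of the spherical model \cite{BK52} with one constraint per site \cite{Kno73}. The theorems above rest on the following comparison.

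\begin{theorem}[Comparison with the spherical model]\label{thm:comparison}
There is a universal constant $c_1\ge1$ such that for every finite connected graph, all weights $W$, and all $x,\rho\in\Lambda$,
\begin{align}
E^W[\psi_x^{-2}]&\le\big(K^{W/3}_{x\rho}\big)^{-2},\label{eq:lower}\\
E^W[\psi_x^{1/4}]&\le16\big(K^k_{x\rho}\big)^4\quad\text{if }k_e\ge c_1\max\{W_e,1\}\text{ for all }e\in E.\label{eq:upper}
\end{align}
\end{theorem}

By Jensen's inequality, \eqref{eq:lower} implies $E^W[\psi_x^{1/4}]\ge(K^{W/3}_{x\rho})^{1/4}$. Thus the same fractional moment is bounded from both sides.

\paragraph{Discussion.}
The bound \eqref{eq:lower} combines a Ward identity with Thomson's principle. The idea of using these two tools together is due to \cite{DSZ10}. Fractional moments as in \eqref{eq:upper} come from localization theory \cite{AM93,DS10}.

To prove \eqref{eq:upper}, we show that $E^W[\psi_x^{1/4}]$ is either small compared with its values around $x$, or grows quickly when the weights around $x$ are raised. This resembles sprinkling in percolation. The difficulty is that on a general graph, an iteration of this step may raise the same weights arbitrarily often. We therefore maximize the ratio of the two sides of \eqref{eq:upper} over all vertices and all couplings at once. The weights are raised along a rank-one perturbation of $K^k$, which changes the right-hand side only by a bounded factor.

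\paragraph{How this paper is organized.}
Section \ref{sec:weight} describes how the field depends on a single weight. Theorem \ref{thm:comparison} is proved in Section \ref{sec:sigma}. Section \ref{sec:infinite} passes to infinite graphs and proves the remaining results. Appendix \ref{sec:ig} contains two computations with inverse Gaussian distributions. For electrical networks, we refer to \cite[Chapter 2]{LP16}.

\section{Dependence on a single weight}\label{sec:weight}

In this section and the next, $G$ is finite.

\subsection{Restriction to one or two vertices}

\paragraph{Notation.}
We set $W_{ij}=0$ for $\{i,j\}\notin E$ and $\chi_e=\cosh\nabla_eu$. For $i\in\Lambda_-$, let $2\beta_i=\sum_jW_{ij}\psi_j/\psi_i$, and let $H=2\diag(\beta)-W$ on $\Lambda_-\times\Lambda_-$. Then, $(\psi_iH_{ij}\psi_j)_{i,j}$ is the Laplacian for the conductances $W_{ij}\psi_i\psi_j$ with a Dirichlet condition at $\rho$. Fix $x\in\Lambda_-$, and let $\theta$ be the unit current flow from $x$ to $\rho$ in this network. With the convention $H^{-1}_{x\rho}=0$, one has
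\begin{align}\label{eq:flow}
\theta_{ij}=\frac{W_{ij}}{\psi_x}\big(H^{-1}_{xi}\psi_j-H^{-1}_{xj}\psi_i\big),
\qquad
\mathcal R:=\sum_{e}\frac{\theta_e^2}{W_e\psi_i\psi_j}=\frac{H^{-1}_{xx}}{\psi_x^2}.
\end{align}

\begin{fact}[{\cite{STZ17}, \cite[Lemma 5]{SZ19}; see also \cite[Section 2.2]{DMR24}}]\label{fact:restriction}
\mbox{}\\
Let $\Lambda_-$ be the disjoint union of $I$ and $J$. The law of $\beta_I$ depends only on $W_{II}$ and the sums $\sum_{j\notin I}W_{ij}$, $i\in I$. For $j,l\notin I$, define the effective weights
\begin{align}\label{eq:effective}
W^J_{jl}=W_{jl}+W_{jI}(H_{II})^{-1}W_{Il}.
\end{align}
Set $H^J=2\diag(\beta_J)-W^J_{JJ}$, $\Gamma=(H^J)^{-1}$, and $\eta=W^J_{J\rho}$. Then, $\Gamma=[H^{-1}]_{JJ}$ and $\psi_J=\Gamma\eta$. Given $\beta_I$, the diagonal of $H^J$ has the density
\begin{align}\label{eq:density}
\frac{1_{\{H^J>0\}}}{\sqrt{(2\pi)^{|J|}\det H^J}}
\exp\Big(\sk{\eta,1}-\tfrac12\sk{1,H^J1}-\tfrac12\sk{\eta,\Gamma\eta}\Big).
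\end{align}
\end{fact}

For $J=\{x\}$, we write $w=W^J_{x\rho}$ and $z=H^J\le2\beta_x$. Given $w$, the variable $z$ has a density proportional to $z^{-1/2}e^{-(z+w^2/z)/2}$, and
\begin{align}\label{eq:one-vertex}
\psi_x=\frac wz\sim\ig(1,w),\qquad \mathcal R=\frac1{z\psi_x^2}=\frac1{w\psi_x}.
\end{align}
In particular, $E^W[\psi_x]=1$.

The density \eqref{eq:mu} decays doubly exponentially. Hence all moments of $\psi$ are finite and smooth in $W$. Moreover, the expectations considered in this section, and their derivatives, are continuous when we add edges with weights tending to $0$. If $W'$ differs from $W$ only at $e$ and $W'_e\ge W_e$, we read off from \eqref{eq:mu} that
\begin{align}\label{eq:change}
1\le e^{(W'_e-W_e)(\chi_e-1)}\frac{d\mu^{W'}}{d\mu^W}\le\sqrt{W'_e/W_e}.
\end{align}

\subsection{Derivatives and convexity}

We abbreviate $m_y(W)=E^W[\psi_y^{1/4}]\le1$ and $\partial_e=\partial/\partial W_e$. The monotonicity in the next lemma and the reduction to two vertices are due to Poudevigne \cite{Pou24}. We need a formula for the derivative.

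\begin{lemma}[Derivative of the fractional moment]\label{le:derivative}
\mbox{}\\
The function $m_x$ is non-decreasing and concave in each $W_e$, and
\begin{align}\label{eq:derivative}
\partial_em_x(W)=\frac3{16}\int_0^\infty\frac{e^{-2s}}{(W_e+s)^2}\,
E^{W+s1_e}\big[\psi_x^{1/4}\theta_e^2\big]\,ds,
\end{align}
where $\theta$ is formed with the weights $W+s1_e$. If $W_e\ge1$, then
\begin{align}\label{eq:derivative-bound}
W_e\,\partial_em_x(W)\ge\frac3{64}\,E^W\Big[\psi_x^{1/4}\frac{\theta_e^2}{W_e\chi_e}\Big].
\end{align}
\end{lemma}

\begin{proof}
By continuity, we may assume that all vertices in $\Lambda_-$ are adjacent to $\rho$. Apply Fact \ref{fact:restriction} with $J=e\setminus\{\rho\}$ and condition on $\beta_I$, whose law does not depend on $W_e$. The effective weight of $e$ is $t=W_e+t_0$ with $t_0\ge0$. Neither $t_0$ nor the other effective weights depend on $W_e$. Block inversion of $H$ gives $\psi^0\ge0$ and $p\in[0,\infty)^J$, also determined by $\beta_I$ and the other weights, with
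\begin{align}
\psi_x=\psi^0+\sk{p,\Gamma\eta},\qquad (H^{-1}_{xj})_{j\in J}=\Gamma p.
\end{align}
For $\lambda>0$, consider the following conditional expectations as functions of $t$:
\begin{align}
Z(t)=E^W[e^{-\lambda\psi_x}|\beta_I],\qquad
S(t)=\lambda^2E^W\big[(\psi_x\theta_e/W_e)^2e^{-\lambda\psi_x}\big|\beta_I\big].
\end{align}
We claim that $Z$ is non-increasing and convex, and that
\begin{align}\label{eq:Z}
-Z'(t)=\int_0^\infty e^{-2s}S(t+s)\,ds.
\end{align}

Suppose first that $e=\{i,\rho\}$. Then, $\psi_i\sim\ig(1,t)$ and $\psi_x|\theta_e|/W_e=p\psi_i/t$. By \eqref{eq:laplace}, we have $Z=e^{-\lambda\psi^0}y$ and $S=e^{-\lambda\psi^0}\nu^2t^{-2}\partial_\nu^2y$, where $y$ is the function from Lemma \ref{le:ode} with $\omega=0$ and $\nu=\lambda p$. That lemma gives the claim.

Now let $|J|=2$, and label the elements of $J$ by $1,2$. Write $p\wedge\eta=p_1\eta_2-p_2\eta_1$. From \eqref{eq:flow} and $\det\Gamma=\Gamma_{12}/t$, we get
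\begin{align}\label{eq:wedge}
\psi_x|\theta_e|/W_e=|p\wedge\eta|\,\Gamma_{12}/t.
\end{align}
Multiplying \eqref{eq:density} by $e^{-\lambda\sk{p,\Gamma\eta}}$ replaces $\sk{\eta,\Gamma\eta}$ by $\operatorname{tr}(\Gamma M)$, where
\begin{align}
M=\eta\eta^T+\lambda(p\eta^T+\eta p^T),\qquad \det M=-\lambda^2(p\wedge\eta)^2.
\end{align}
Define $\mu_1,\mu_2>0$ and $B\ge1$ by $M_{11}=\mu_1^2$, $M_{22}=\mu_2^2$, and $M_{12}=B\mu_1\mu_2$. With $Y=\mu_1\mu_2\Gamma_{12}$, one has
\begin{align}
\operatorname{tr}(\Gamma M)=\sk{\mu,\Gamma\mu}+2(B-1)Y,\qquad
\lambda^2(p\wedge\eta)^2\,\Gamma_{12}^2=(B^2-1)Y^2.
\end{align}
Let $E_\mu$ refer to the density \eqref{eq:density} with $\eta$ replaced by $\mu$. Using \eqref{eq:wedge}, we obtain
\begin{align}
Z(t)=C\,E_\mu\big[e^{-(B-1)Y}\big],\qquad
S(t)=C\,\frac{B^2-1}{t^2}\,E_\mu\big[Y^2e^{-(B-1)Y}\big],
\end{align}
where $C=\exp(\sk{\eta-\mu,1}-\lambda\psi^0)$ does not depend on $t$. Take the random variable $\omega$ from Lemma \ref{le:three} and set $\nu=B\omega$. By \eqref{eq:laplace}, the functions $Z$ and $S$ are the averages over $\omega$ of $Ce^\omega y$ and $Ce^\omega(\nu^2-\omega^2)t^{-2}\partial_\nu^2y$, respectively. The claim follows again from Lemma \ref{le:ode}.

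For some $c>0$, one has $\psi^{1/4}=c\int_0^\infty(1-e^{-\lambda\psi})\lambda^{-5/4}\,d\lambda$. Differentiating twice gives $c\int_0^\infty\lambda^{3/4}e^{-\lambda\psi}\,d\lambda=\frac3{16}\psi^{-7/4}$. Thus, averaging the claim over $\beta_I$ and $\lambda$ proves monotonicity, concavity, and \eqref{eq:derivative}. To justify the interchanges with the derivative, here and for $\omega$, integrate over an interval of values of $W_e$ and use Tonelli's theorem.

Finally, fix $u$ and raise the conductance of $e$ from $C_e$ to $C'_e$. The voltage across $e$ is divided by $1+(C_e'-C_e)r$, where $r\le1/C_e$ is the effective resistance between its endpoints. Hence $|\theta_e|$ does not decrease. We insert this in \eqref{eq:derivative}, together with \eqref{eq:change} and $(W_e+s)^{-2}\ge W_e^{-2}e^{-2s}$. The integral over $s$ yields the factor $(3+\chi_e)^{-1}\ge(4\chi_e)^{-1}$, and \eqref{eq:derivative-bound} follows.
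\end{proof}

The next lemma is used only for the inequality $a_c\le W_c+1$.

\begin{lemma}[Mean effective weight]\label{le:convex}
The expectation $E^W[w]$ is a convex function of $1/W_e$ for each $e$. This remains true if a fixed non-negative number is added to the weight of $e$.
\end{lemma}

\begin{proof}
Again, assume that all vertices in $\Lambda_-$ are adjacent to $\rho$. The variable $w$ depends on the field only through $\beta_{\Lambda\setminus\{x,\rho\}}$, whose law is unchanged if $x$ and $\rho$ are identified. Apply Fact \ref{fact:restriction} to the resulting graph with $J=e\setminus\{x,\rho\}$ and condition on $\beta_I$. Let $p$ and $q$ be the effective weights \eqref{eq:effective} from $J$ to $x$ and to $\rho$, respectively. Then, $\eta=p+q$ and $w=W^J_{x\rho}+\sk{p,\Gamma q}$. Let $t=W_e+t_0$ be the effective weight of $e$, where $t_0\ge0$ includes any added number.

If $J=\emptyset$, then $w=t$. If $|J|=1$, the conditional mean of $\sk{p,\Gamma q}$ is $pq/(p+q)$, and one of $p,q$ equals $t$. If $|J|=2$, then $\Gamma\eta$ has conditional mean $(1,1)$. This expresses the means of $\Gamma_{11}$ and $\Gamma_{22}$ through that of $\Gamma_{12}$. By Lemma \ref{le:three} with $\mu=\eta$, the conditional mean of $\sk{p,\Gamma q}$ equals
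\begin{align}
\frac{p_1q_1}{\eta_1}+\frac{p_2q_2}{\eta_2}
+\frac{(p\wedge q)^2}{(\eta_1\eta_2)^2}\,E\Big[\frac{t\omega}{t+\omega}\Big].
\end{align}
In each case we obtain a non-increasing convex function of $1/t$. Since $1/t$ is a concave function of $1/W_e$, the lemma follows.
\end{proof}

\section{Proofs for the non-linear hyperbolic sigma model}\label{sec:sigma}

\subsection{The spherical model and the lower bound}

\begin{lemma}[Spherical correlations as potentials]\label{le:spherical}
\mbox{}\\
The matrix $K=K^k$ exists, is unique, and has entries in $(0,1]$. Let $x\ne\rho$, and set $h_y=K_{y\rho}$ and $\pi_y=h_xK_{yx}/h_y$. Then, $\pi_x=1$, $\pi_\rho=h_x^2$, $\pi\le1$, and
\begin{align}\label{eq:energy}
\sum_ek_eh_ih_j(\nabla_e\pi)^2=h_x^2(1-h_x^2).
\end{align}
The effective resistance between $x$ and $\rho$ for the conductances $k_{ij}h_ih_j$ equals $h_x^{-2}-1$. If $\{i,j\}\in E$ and $k_{ij}\ge1$, then $h_i\ge h_j/2$.
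\end{lemma}

\begin{proof}
The function $v\mapsto\log\det(\diag(v)-k)-\sum_yv_y$ is strictly concave on the set where the matrix is positive definite. It tends to $-\infty$ at the boundary of this set and at infinity. Its unique critical point is characterized by the inverse matrix having diagonal $1$. The entries of this inverse are positive by the Neumann series.

Since $K^{-1}h=1_\rho$ and $K^{-1}(h\pi)=h_x1_x$, we have
\begin{align}
\sum_jk_{ij}h_ih_j(\pi_i-\pi_j)
&=h_i\big(K^{-1}(h\pi)\big)_i-h_i\pi_i(K^{-1}h)_i\nonumber\\
&=h_x^2(1_{\{i=x\}}-1_{\{i=\rho\}}).
\end{align}
Thus $\pi$ is the potential of a current of strength $h_x^2$ from $x$ to $\rho$, with voltage $1-h_x^2$. This gives the energy and the resistance, and the maximum principle gives $\pi\le1$.

Apply the resistance formula to the pair $(i,j)$ in place of $(x,\rho)$, and keep only the edge $\{i,j\}$. We get $K_{ij}^{-2}-1\le(k_{ij}K_{ij})^{-1}$, so $K_{ij}\ge1/2$ if $k_{ij}\ge1$. Finally, $K_{ij}h_j\le h_i$. This is trivial for $j=\rho$ and is otherwise the inequality $\pi_i\le1$ for $x=j$.
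\end{proof}

\begin{lemma}[Negative moments]\label{le:lower}
Let $\varphi:\Lambda\to(0,1]$ with $\varphi_\rho=1$. Let $r_x$ be the effective resistance between $x$ and $\rho$ for the conductances $W_{ij}\varphi_i\varphi_j$. If $\varphi_x^2(1+3r_x)\le1$ for all $x\in\Lambda_-$, then $E^W[\psi_x^{-2}]\le\varphi_x^{-2}$ for all $x$.
\end{lemma}

\begin{proof}
By \eqref{eq:one-vertex} and \eqref{eq:moments}, one has the identity
\begin{align}
E^W[\psi_x^{-2}]=1+3E^W[\mathcal R].
\end{align}
Let $A=\max_y\varphi_y^2E^W[\psi_y^{-2}]<\infty$. If the maximum is attained at $\rho$, then $A=1$. Otherwise, let it be attained at $x\in\Lambda_-$. Cauchy--Schwarz gives $E^W[(\psi_i\psi_j)^{-1}]\le A/(\varphi_i\varphi_j)$. We bound $\mathcal R$ by Thomson's principle, using the deterministic flow that realizes $r_x$. This yields $E^W[\mathcal R]\le Ar_x$ and therefore
\begin{align}
A\varphi_x^{-2}\le1+3Ar_x\le1+A(\varphi_x^{-2}-1).
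\end{align}
Hence $A\le1$.
\end{proof}

\subsection{The upper bound}

We first interpolate between two energies of the flow $\theta$. One is $\mathcal R$, and the other is the energy appearing in \eqref{eq:derivative-bound}.

\begin{lemma}[Differential inequality]\label{le:inequality}
There is a universal constant $c_2$ with the following property. Assume that $W_e\ge1$ for all $e$. For all $b\in(0,1]^E$ and all $f:\Lambda\to\R$ with $f_x=1$ and $f_\rho=0$,
\begin{align}\label{eq:inequality}
m_x\le c_2\Big(\sum_eb_eW_e\,\partial_em_x\Big)^{7/15}
\Big(\sum_e\frac{W_e}{b_e}(\nabla_ef)^2(m_i+m_j)\Big)^{8/15}.
\end{align}
\end{lemma}

\begin{proof}
Set
\begin{align}
N=\sum_e\frac{b_e\theta_e^2}{W_e\chi_e},\qquad
Q=\sum_eW_e(\nabla_ef)^2\Big(\frac{\chi_e}{b_e}\Big)^{7/8}(\psi_i\psi_j)^{1/8}.
\end{align}
Since $\theta$ is a unit flow from $x$ to $\rho$, H\"older's inequality gives
\begin{align}
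1=\sum_e\theta_e\nabla_ef\le N^{7/16}\,\mathcal R^{1/16}\,Q^{1/2}.
\end{align}
We insert $\mathcal R=1/(z\psi_x^2)$, raise to the power $16/15$, and multiply by $\psi_x^{7/60}$. Taking expectations and applying H\"older's inequality again, we obtain
\begin{align}\label{eq:hoelder}
E^W\big[\psi_x^{1/4}z^{1/15}\big]\le E^W\big[\psi_x^{1/4}N\big]^{7/15}E^W[Q]^{8/15}.
\end{align}

Condition on $w$ and tilt the law of $z$ by $\psi_x^{1/4}=(w/z)^{1/4}$. The resulting density is proportional to $z^{-3/4}e^{-z/2}$ times the increasing function $e^{-w^2/(2z)}$. It therefore dominates a fixed Gamma distribution stochastically. Hence the left-hand side of \eqref{eq:hoelder} is at least a universal constant times $m_x$.

The first expectation on the right is bounded using \eqref{eq:derivative-bound}. For the second, let $W'$ be obtained from $W$ by halving $W_e$. We have $\chi_e\le2e^{W_e(\chi_e-1)/2}$. By \eqref{eq:change} and monotonicity,
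\begin{align}
E^W[\chi_e\psi_i^{1/4}]\le2\sqrt2\,m_i(W')\le2\sqrt2\,m_i(W),
\end{align}
and the same holds for $j$. Since $\chi_e/b_e\ge1$ and $2(\psi_i\psi_j)^{1/8}\le\psi_i^{1/4}+\psi_j^{1/4}$, the expectation $E^W[Q]$ is at most $\sqrt2$ times the last sum in \eqref{eq:inequality}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
By Lemma \ref{le:spherical}, the function $\varphi_y=K^{W/3}_{y\rho}$ satisfies the hypothesis of Lemma \ref{le:lower} with equality. This proves \eqref{eq:lower}.

We turn to \eqref{eq:upper}. For a constant $c_1\ge1$ to be chosen below, define
\begin{align}
A=\sup\Big\{\frac{m_y(k/c_1)}{(K^k_{y\rho})^4}:\ y\in\Lambda,\ k\in[c_1,\infty)^E\Big\}.
\end{align}
Lemma \ref{le:spherical} gives $K^k_{y\rho}\ge2^{-|\Lambda|}$ for these $k$, so $A<\infty$. Since $m_y$ is monotone in the weights, it suffices to show $A\le16$.

Fix $k\in[c_1,\infty)^E$ and $x\in\Lambda$, and use the notation of Lemma \ref{le:spherical}. If $h_x>1/2$, the ratio for $(x,k)$ is at most $16$. Assume from now on that $h_x\le1/2$. We show that the ratio is then at most $A/2$.

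\smallskip\noindent\emph{Raising the couplings.}
Set $v_y=K_{yx}$. For $\lambda\in[0,1]$, the inverse of $K+\lambda vv^T$ equals $K^{-1}-\frac\lambda{1+\lambda}1_x1_x^T$ and hence has the same off-diagonal entries as $K^{-1}$. Normalizing the diagonal with $d_y=(1+\lambda v_y^2)^{1/2}\in[1,\sqrt2]$, we see that
\begin{align}
K^{k(\lambda)}_{yy'}=\frac{K_{yy'}+\lambda v_yv_{y'}}{d_yd_{y'}}
\qquad\text{for}\qquad k_{ij}(\lambda)=k_{ij}d_id_j\ge c_1.
\end{align}
Because $v_yv_\rho=\pi_yh_y\le h_y$, it follows that $K^{k(\lambda)}_{y\rho}\le2h_y$. With $W(\lambda)=k(\lambda)/c_1$, the definition of $A$ gives
\begin{align}\label{eq:apriori}
m_y(W(\lambda))\le16Ah_y^4\qquad\text{for all }y\in\Lambda,\ \lambda\in[0,1].
\end{align}
Set $b_e=(v_i^2+v_j^2)/2\in(0,1]$. Then, $\frac d{d\lambda}\log W_e(\lambda)\ge b_e/2$. Apply the mean value theorem to $\lambda\mapsto m_x(W(\lambda))$. Since all $\partial_em_x$ are non-negative, \eqref{eq:apriori} yields some $\lambda\in(0,1)$ with
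\begin{align}\label{eq:first-factor}
\sum_eb_eW_e(\lambda)\,\partial_em_x(W(\lambda))\le32Ah_x^4.
\end{align}

\smallskip\noindent\emph{Choice of the test function.}
Let $f=\max\{2\pi-1,0\}$. Then, $f_x=1$, $f_\rho=0$, and $|\nabla_ef|\le2|\nabla_e\pi|$. If $\nabla_ef\ne0$, one endpoint of $e$, say $i$, satisfies $\pi_i>1/2$. This means $h_i<2h_xv_i$ and implies $h_i^2\le8h_x^2b_e$. Since $h_j/h_i\in[\frac12,2]$, we get
\begin{align}
h_i^4+h_j^4\le9h_i^3h_j\le72\,h_x^2\,b_e\,h_ih_j.
\end{align}
Combining this with $W_e(\lambda)\le2k_e/c_1$, \eqref{eq:apriori}, and \eqref{eq:energy}, we find
\begin{align}\label{eq:second-factor}
\sum_e\frac{W_e(\lambda)}{b_e}(\nabla_ef)^2(m_i+m_j)(W(\lambda))
&\le\frac{10^4Ah_x^2}{c_1}\sum_ek_eh_ih_j(\nabla_e\pi)^2\nonumber\\
&\le\frac{10^4Ah_x^4}{c_1}.
\end{align}

\smallskip\noindent\emph{Conclusion.}
We apply Lemma \ref{le:inequality} with the weights $W(\lambda)\ge1$ and insert \eqref{eq:first-factor} and \eqref{eq:second-factor}:
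\begin{align}
m_x(k/c_1)\le m_x(W(\lambda))\le c_2\,32^{7/15}\big(10^4/c_1\big)^{8/15}Ah_x^4.
\end{align}
For a sufficiently large universal $c_1$, the right-hand side is at most $Ah_x^4/2$. Taking the supremum over $(x,k)$ gives $A\le\max\{16,A/2\}$, and thus $A\le16$.
\end{proof}

\section{Application to vrjp and errw}\label{sec:infinite}

\subsection{Critical weights}

From now on, $G$ is infinite. Let $\Lambda_n\uparrow\Lambda$ be finite connected sets. The wired graph $G_n$ is obtained by contracting $\Lambda\setminus\Lambda_n$ to a pinning point $\rho$ and adding the weights of parallel edges. We denote its field by $\psi^{(n)}$. The symbol $\E$ includes the average over the weights if these are random.

\begin{fact}[{\cite[Theorem 1]{SZ19}}]\label{fact:sz}
For any positive weights, the fields $\psi^{(n)}$ can be realized on one probability space so that they converge almost surely. The limit either vanishes identically or is everywhere positive. Vrjp is a mixture of Markov chains, which are recurrent in the first case and transient in the second.
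\end{fact}

Fix $x\in\Lambda$. It follows that vrjp is recurrent if and only if $\psi^{(n)}_x\to0$ in probability. Since $\psi^{(n)}_x$ has mean one, this is equivalent to $\E[(\psi^{(n)}_x)^{1/4}]\to0$. Conditioning on the weights in Fact \ref{fact:mixture} gives the same criterion for errw.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $W>3\kappa(G)$. Choose a bounded $\varphi$ and $\varepsilon\in(0,1)$ with $3\varphi_y^2R_\varphi(y)/W\le1-\varepsilon$ for all $y$. Rescale $\varphi$ so that $\varphi^2\le\varepsilon$. Wiring and setting $\varphi_\rho=1$ can only decrease the resistances. Lemma \ref{le:lower} therefore gives $\E[(\psi^{(n)}_x)^{-2}]\le\varphi_x^{-2}$ for all large $n$. By Fact \ref{fact:sz}, vrjp is almost surely transient. Hence $W_c\le3\kappa(G)$.

Next, suppose that vrjp is not recurrent for some $W\ge1$. Consider the spherical model on $G_n$ whose couplings are $c_1$ times the wired weights, and let $h^{(n)}_y$ be its entry at $(y,\rho)$. By \eqref{eq:upper}, the sequence $h^{(n)}_x$ does not tend to $0$. Along a subsequence, $h^{(n)}$ converges pointwise to a function $\varphi\le1$ with $\varphi_x>0$. By Lemma \ref{le:spherical}, we have $\varphi_i\ge\varphi_j/2$ for neighbors, so $\varphi$ is everywhere positive. Let $f$ have finite support and $f_y=1$. For large $n$, the Dirichlet principle and Lemma \ref{le:spherical} give
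\begin{align}
c_1W\sum_eh^{(n)}_ih^{(n)}_j(\nabla_ef)^2\ge\big((h^{(n)}_y)^{-2}-1\big)^{-1}\ge(h^{(n)}_y)^2.
\end{align}
Passing to the limit and optimizing over $f$, we conclude that
\begin{align}\label{eq:regular}
0<\varphi\le1,\qquad\varphi_j\le2\varphi_i\ \text{ for }\{i,j\}\in E,\qquad
\sup_y\varphi_y^2R_\varphi(y)\le c_1W.
\end{align}
This proves $\kappa(G)\le c_1\max\{W_c,1\}$.

It remains to compare the two processes. By the concavity in Lemma \ref{le:derivative} and Jensen's inequality, applied to one edge at a time, $\E[(\psi_x^{(n)})^{1/4}]$ is no larger for independent $\operatorname{Gamma}(a,1)$ weights than for the constant weight $a$. Hence $W_c\le a_c$.

Conversely, let errw be recurrent for some $a>1$, and let $w_n$ be the effective weight between $x$ and $\rho$ in $G_n$. By \eqref{eq:one-vertex}, the convergence $\psi^{(n)}_x\to0$ in probability is equivalent to $w_n\to0$ in probability. Moreover, \eqref{eq:moments} yields
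\begin{align}
w_n+1=\E[z\,|\,w_n]\le\E[2\beta_x\,|\,w_n].
\end{align}
By Fact \ref{fact:restriction}, the law of $2\beta_x$ does not depend on $n$, and its mean is $1+a\deg(x)$. Thus the $w_n$ are uniformly integrable, and $\E[w_n]\to0$. We have $\E[1/W_e]=1/(a-1)$. Lemma \ref{le:convex} and Jensen's inequality show that $\E[w_n]\to0$ holds for the constant weight $a-1$ as well. So vrjp with this weight is recurrent, and $a_c\le W_c+1$ follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geometry}]
The upper bound in item 1 comes from $\varphi\equiv1$. For the lower bound, we may assume that $G$ is transient, since otherwise $\kappa(G)=\infty$. Let $g$ be the Green function of the graph Laplacian, so that $g(x,x)=R(x)$. Fix $o\in\Lambda$ and $\lambda>0$, and set $\zeta=1+\lambda g(o,\cdot)$. For finitely supported $f$, summation by parts gives
\begin{align}
\sum_e\zeta_i\zeta_j\big(\nabla_e(f/\zeta)\big)^2=\sum_e(\nabla_ef)^2-\frac{\lambda}{\zeta_o}f_o^2.
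\end{align}
Inverting this rank-one perturbation shows $\zeta_x^2R_\zeta(x)=R(x)+\lambda g(o,x)^2$. Any bounded $\varphi$ can be rescaled so that $\sup\varphi/\zeta=1$. Then, $R_\varphi\ge R_\zeta$, and hence
\begin{align}
\sup_x\varphi_x^2R_\varphi(x)\ge\inf_x\big(R(x)+\lambda g(o,x)^2\big).
\end{align}
Letting $\lambda\to\infty$ proves item 1.

For item 2, recall that the escape probability from $x$ equals the effective conductance to infinity divided by the total conductance $C_x=\sum_jC_{xj}$. Let the degrees be bounded by $d$. If there is a transient phase, take $C_{ij}=\varphi_i\varphi_j$ with $\varphi$ as in \eqref{eq:regular}. All escape probabilities are then at least $1/(2dc_1W)$. Conversely, let $C$ be bounded with escape probabilities at least $\varepsilon>0$. The function $\varphi_x=\sqrt{C_x}$ is bounded and satisfies $\varphi_i\varphi_j\ge C_{ij}$. Hence $\kappa(G)\le1/\varepsilon$.

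For item 3, let $G$ have a transient phase and take $\varphi$ as in \eqref{eq:regular}. Let $\Phi$ be a rough isometry from $G$ to $G'$ with rough inverse $\Psi$, and set $\varphi'=\varphi\circ\Psi$. Given a vertex $y$ of $G'$, take a unit flow from $\Psi(y)$ to infinity with energy $R_\varphi(\Psi(y))$. Replace each edge $\{i,j\}$ by a shortest path from $\Phi(i)$ to $\Phi(j)$, and add a unit flow along a shortest path from $y$ to $\Phi(\Psi(y))$. These paths have bounded length, and each edge of $G'$ lies on boundedly many of them. Along the path replacing $\{i,j\}$, the function $\varphi'$ is comparable to $\varphi_i$. Thus $R_{\varphi'}(y)$ is at most a constant times $R_\varphi(\Psi(y))+\varphi_{\Psi(y)}^{-2}$, and $\kappa(G')<\infty$.
\end{proof}

\subsection{Positive recurrence}

\begin{proof}[Proof of Theorem \ref{thm:posrec}]
Let $\rho$ be the starting point, and let $V$ bound the sizes of the balls of radius $n$. Set $L=c_1\max\{W,1\}$ and $\varepsilon=1/(2LV)$. Take any finite connected subgraph $\tilde G\ni\rho$, without wiring. Let $\tilde\Delta\ge0$ be its Laplacian and $g=(\tilde\Delta+\varepsilon)^{-1}$.

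By hypothesis, each $y$ admits a function $0\le f\le1$, supported in the ball of radius $n$ around $y$, with $f_y=1$ and energy at most $1/(2L)$. Restricting $f$ to $\tilde G$, we obtain
\begin{align}
g_{yy}\ge\sk{f,(\tilde\Delta+\varepsilon)f}^{-1}\ge L.
\end{align}
The matrix with entries $g_{xy}/\sqrt{g_{xx}g_{yy}}$ equals $K^k$ for $k_{ij}=\sqrt{g_{ii}g_{jj}}\ge L$. Thus, \eqref{eq:upper} gives $\E[\psi_x^{1/4}]\le16(K^k_{x\rho})^4$ on $\tilde G$ for the constant weight $W$. By concavity, the same bound holds for independent $\operatorname{Gamma}(W,1)$ weights. We have $K^k_{x\rho}\le\min\{1,g_{x\rho}\}$ and $\sum_xg_{x\rho}=1/\varepsilon$. In both cases, H\"older's inequality yields
\begin{align}\label{eq:summable}
\sum_e\E\big[(W_e\psi_i\psi_j)^{1/16}\big]
\le4W^{1/16}\sum_eK^k_{i\rho}K^k_{j\rho}\le\frac{4dW^{1/16}}\varepsilon.
\end{align}

Now let $\tilde G$ increase to $G$. By \eqref{eq:change}, one has $\E[e^{W_e(\chi_e-1)/2}]\le\sqrt2$. Hence the joint laws of the weights and of $u$ are tight. The probability of a fixed finite path is the same on $G$ as on all large $\tilde G$. By Fact \ref{fact:mixture}, it is the expectation of a bounded continuous function of finitely many conductances. Therefore every weak limit is a mixing measure for the process on $G$. By \eqref{eq:summable} and Fatou's lemma, the conductances are almost surely summable under this limit. The corresponding reversible chains are positive recurrent.
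\end{proof}

\appendix
\section{Facts about inverse Gaussians}\label{sec:ig}

The distribution $\ig(\mu,\lambda)$ has the density $\sqrt{\lambda/(2\pi s^3)}\exp(-\lambda(s-\mu)^2/(2\mu^2s))$ on $(0,\infty)$ and mean $\mu$. If $X\sim\ig(1/w,1)$, then $\psi=wX\sim\ig(1,w)$. We use the standard formulas
\begin{align}
E[e^{-sX}]&=\exp\big(w-\sqrt{w^2+2s}\big),\qquad s\ge0,\label{eq:laplace}\\
E[\psi^{-1}]&=1+\frac1w,\qquad E[\psi^{-2}]=1+\frac3w+\frac3{w^2}.\label{eq:moments}
\end{align}

\begin{lemma}[A differential equation]\label{le:ode}
Let $0\le\omega\le\nu$. For $t>0$, set $y=\exp(t-\sqrt{t^2+2\nu t+\omega^2})$ and $\sigma=(\nu^2-\omega^2)t^{-2}\partial_\nu^2y$. As a function of $t$, $y$ is non-increasing and convex, and
\begin{align}
-y'(t)=\int_0^\infty e^{-2s}\sigma(t+s)\,ds.
\end{align}
\end{lemma}

\begin{proof}
Let $r$ denote the square root. Then, $r'>0$, $(r')^2-1=(\nu^2-\omega^2)r^{-2}$, and $r''=-(\nu^2-\omega^2)r^{-3}$. Hence $t-r$ is non-increasing and convex, and so is $y$. Furthermore,
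\begin{align}
y''-2y'=(\nu^2-\omega^2)(r^{-2}+r^{-3})y,\qquad\partial_\nu^2y=t^2(r^{-2}+r^{-3})y.
\end{align}
Thus $(e^{-2t}y')'=e^{-2t}\sigma$. Since $y'$ is bounded at infinity, integration gives the claim.
\end{proof}

The last lemma expresses that the law of the effective weight of three edges in series does not depend on their order.

\begin{lemma}[Three edges in series]\label{le:three}
Consider the density \eqref{eq:density} for $J=\{1,2\}$ with $H^J_{12}=-t$ and $\eta=(\mu_1,\mu_2)$, where $t,\mu_1,\mu_2>0$. Then, $Y=\mu_1\mu_2\Gamma_{12}$ has the same law as $t\omega X$. Here, the law of $\omega>0$ depends only on $\mu_1,\mu_2$, and $X\sim\ig(1/(t+\omega),1)$ given $\omega$.
\end{lemma}

\begin{proof}
Let $D=\det H^J$, so that $Y=t\mu_1\mu_2/D$. Write the diagonal entries of $H^J$ as $z_{1,2}=\sqrt{D+t^2}\,e^{\pm s}$. Then, $dz_1\,dz_2=dD\,ds$, and the exponent in \eqref{eq:density} equals
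\begin{align}
t+\mu_1+\mu_2-\frac{t\mu_1\mu_2}D
-\frac{z_1}2\Big(1+\frac{\mu_2^2}D\Big)-\frac{z_2}2\Big(1+\frac{\mu_1^2}D\Big).
\end{align}
After a shift of $s$, the last two terms become
\begin{align}
-\frac1D\sqrt{(D+t^2)(D+\mu_1^2)(D+\mu_2^2)}\,\cosh s.
\end{align}
Hence the laws of $D$ and $Y$ are symmetric in $(\mu_1,t,\mu_2)$. We may therefore take $H^J_{12}=-\mu_2$ and $\eta=(\mu_1,t)$ instead. In this case, $Y=\mu_1t\,\Gamma_{12}=t\omega\Gamma_{22}$ with $\omega=\mu_1\mu_2/z_1$. By Fact \ref{fact:restriction}, the law of $z_1$ depends only on $\mu_1+\mu_2$. Given $z_1$, the effective weight from vertex $2$ to the pinning point is $t+\omega$, and so $\Gamma_{22}\sim\ig(1/(t+\omega),1)$.
\end{proof}

\begin{thebibliography}{DMR24}

\bibitem[ACK14]{ACK14} O.~Angel, N.~Crawford, and G.~Kozma. Localization for linearly edge reinforced random walks. \emph{Duke Math. J.}, 163:889--921, 2014.

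\bibitem[AM93]{AM93} M.~Aizenman and S.~Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.}, 157:245--278, 1993.

\bibitem[BK52]{BK52} T.~H. Berlin and M.~Kac. The spherical model of a ferromagnet. \emph{Phys. Rev.}, 86:821--835, 1952.

\bibitem[BS12]{BS12} A.-L. Basdevant and A.~Singh. Continuous-time vertex reinforced jump processes on Galton--Watson trees. \emph{Ann. Appl. Probab.}, 22:1728--1743, 2012.

\bibitem[DHY26]{DHY26} J.~Ding, F.~Huang, and P.~Yang. Exponential decay for the two-dimensional Heisenberg model. arXiv:2611.04908, 2026.

\bibitem[DMR23]{DMR23} M.~Disertori, F.~Merkl, and S.~W.~W. Rolles. Transience of vertex-reinforced jump processes with long-range jumps. arXiv:2305.07359, 2023.

\bibitem[DMR24]{DMR24} M.~Disertori, F.~Merkl, and S.~W.~W. Rolles. Restrictions of some reinforced processes to subgraphs. arXiv:2411.06195, 2024.

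\bibitem[DS10]{DS10} M.~Disertori and T.~Spencer. Anderson localization for a supersymmetric sigma model. \emph{Comm. Math. Phys.}, 300:659--671, 2010.

\bibitem[DST15]{DST15} M.~Disertori, C.~Sabot, and P.~Tarr\`es. Transience of edge-reinforced random walk. \emph{Comm. Math. Phys.}, 339:121--148, 2015.

\bibitem[DSZ10]{DSZ10} M.~Disertori, T.~Spencer, and M.~R. Zirnbauer. Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model. \emph{Comm. Math. Phys.}, 300:435--486, 2010.

\bibitem[DV04]{DV04} B.~Davis and S.~Volkov. Vertex-reinforced jump processes on trees and finite graphs. \emph{Probab. Theory Related Fields}, 128:42--62, 2004.

\bibitem[EST25]{EST25} P.~Easo, F.~Severo, and V.~Tassion. Counting minimal cutsets and $p_c<1$. \emph{Forum Math. Pi}, 2025.

\bibitem[Kno73]{Kno73} H.~J.~F. Knops. Infinite spin dimensionality limit for nontranslationally invariant interactions. \emph{J. Math. Phys.}, 14:1918--1920, 1973.

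\bibitem[KP21]{KP21} G.~Kozma and R.~Peled. Power-law decay of weights and recurrence of the two-dimensional VRJP. \emph{Electron. J. Probab.}, 26, 2021.

\bibitem[LP16]{LP16} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem[Ope26]{OAI26} OpenAI. Exponential decay in two-dimensional classical $O(n)$ models. Preprint, github.com/openai/math, 2026.

\bibitem[Pem88]{Pem88} R.~Pemantle. Phase transition in reinforced random walk and RWRE on trees. \emph{Ann. Probab.}, 16:1229--1241, 1988.

\bibitem[Pou24]{Pou24} R.~Poudevigne-Auboiron. Monotonicity and phase transition for the VRJP and the ERRW. \emph{J. Eur. Math. Soc.}, 26:789--816, 2024.

\bibitem[Sab21]{Sab21} C.~Sabot. Polynomial localization of the 2D-vertex reinforced jump process. \emph{Electron. Commun. Probab.}, 26, 2021.

\bibitem[ST15]{ST15} C.~Sabot and P.~Tarr\`es. Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. \emph{J. Eur. Math. Soc.}, 17:2353--2378, 2015.

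\bibitem[STZ17]{STZ17} C.~Sabot, P.~Tarr\`es, and X.~Zeng. The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs. \emph{Ann. Probab.}, 45:3967--3986, 2017.

\bibitem[SZ19]{SZ19} C.~Sabot and X.~Zeng. A random Schr\"odinger operator associated with the vertex reinforced jump process on infinite graphs. \emph{J. Amer. Math. Soc.}, 32:311--349, 2019.

\end{thebibliography}

\end{document}
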